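# The exact Type-II blow-up rate for mean curvature flow of complete graphs with a cylindrical end

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_0\subset\mathbb R^{n+1}$, $n\ge2$, be a complete graph, smoothly asymptotic to a cylinder whose cross-section shrinks to a round point at time $T$. We assume no symmetry, convexity, smallness or decay rate. We prove that the mean curvature flow of $M_0$ forms a Type-II singularity modelled on the bowl soliton. We compute the blow-up rate, with its constant, and the position of the tip up to $o(1)$. Both are given by the one-dimensional heat equation applied to the extinction times of the horizontal slices of $M_0$. Consequently the slowest possible rate is $\sqrt T\,(T-t)^{-1}|\log(T-t)|^{-1/2}$, there is no fastest rate, and the solutions of Isenberg–Wu and Isenberg–Wu–Zhang are stable under compactly supported graphical perturbations of any size.

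## 1. Introduction

Write points of $\mathbb R^{n+1}$ as $(y,x)\in\mathbb R^n\times\mathbb R$. Let $\mathbf e$ be the vertical unit vector and put $m=n-1\ge1$. The symbol $\sim$ means that the ratio tends to $1$.

### 1.1 Previous results

Sáez and Schnürer [SS] showed that a complete graph over a bounded domain stays smooth under mean curvature flow, and disappears to infinity when the domain becomes extinct. The best results I know on how it disappears are the following.

* Isenberg and Wu [IW] constructed, for each $\gamma>1/2$, solutions over a ball with curvature of order $(T-t)^{-\gamma-1/2}$ and a bowl soliton at the tip.
* Isenberg, Wu and Zhang [IWZ] constructed such solutions with tip mean curvature $\sim a/(T-t)$, for each $a>0$. Both constructions follow Angenent–Velázquez [AV]. The solutions are rotationally symmetric and convex, and start between specially built barriers.
* Maurer [Ma] proved that bounded initial curvature implies smooth convergence to the cylinder at spatial infinity. For rotationally symmetric graphs and certain rates, he related the growth of the initial function to the growth in time of the height on the axis. He also showed that, without control at infinity, the velocity on the axis can be unbounded both above and below.
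* Garfinkle, Isenberg, Knopf and Wu [GIKW1, GIKW2] gave numerical evidence that the solutions of [IW, IWZ] are stable under perturbations near the tip, including non-symmetric ones. They left the proof open.

### 1.2 New results

Let $\mathscr R$ be the set of smooth closed connected embedded hypersurfaces $\Sigma\subset\mathbb R^n$ whose mean curvature flow stays smooth until it shrinks to a round point. Let $\mathsf T(\Sigma)$ be the extinction time. The set $\mathscr R$ contains all convex hypersurfaces [Hu, GH]. For $n=2$ it contains all embedded closed curves [Gr], and $\mathsf T$ is the enclosed area divided by $2\pi$.

**Definition.** Let $\Omega\subset\mathbb R^n$ be a bounded domain with $\partial\Omega\in\mathscr R$, and put $T=\mathsf T(\partial\Omega)$. The graph $M_0$ of $u_0\in C^\infty(\Omega)$ is *admissible* if $u_0\to+\infty$ at $\partial\Omega$ and, as $x\to\infty$, $M_0-x\mathbf e\to\partial\Omega\times\mathbb R$ locally smoothly with multiplicity one.

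A *profile* of $M_0$ is a nondecreasing Lipschitz function $\tau_0$ on $\mathbb R$ with $\tau_0(-\infty)=0$ and
$$\tau_0(x)=\mathsf T(\{u_0=x\})\quad\text{for all large }x.$$
By Lemma 6 below, profiles exist, $\tau_0'>0$ for large $x$, and $\tau_0\to T$, $\tau_0'\to0$ as $x\to\infty$. For a hypersurface of revolution of radius $r(x)$, one has $\tau_0=r^2/2m$ for large $x$.

Fix any profile. With $G_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$, define $\Theta$ and $Y$ by
$$\Theta(\cdot,t)=G_t*\tau_0,\qquad \Theta(Y(t),t)=t\quad(0<t<T).$$
Since $\Theta(\cdot,t)$ increases strictly from $0$ to $T$, the function $Y$ is well defined and smooth.

**Theorem 1.** *Let $M_0$ be admissible and let $M_t=\operatorname{graph}u(\cdot,t)$, $0\le t<T$, be its flow. For $t$ near $T$, $u(\cdot,t)$ has exactly one critical point, a nondegenerate minimum. Let $X(t)$ be the height of this tip and $K(t)=X'(t)$ its mean curvature. As $t\to T$:*

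1. *The flow, centred at the tip and parabolically rescaled by $K(t)$, converges to the unit-speed bowl soliton, smoothly on compact subsets of $\mathbb R^{n+1}\times(-\infty,0]$.*
2. $\displaystyle \sup_{M_t}H\ \sim\ \sqrt n\,\sup_{M_t}|A|\ \sim\ K(t)\ \sim\ Y'(t)\ \sim\ \frac1{\Theta_x(Y(t),t)}.$
3. $X(t)-Y(t)=O\big((\log K(t))^{-3/4}\big)\to0$.

*Moreover, for fixed $t<T$ we have $T-t-\mathsf T(\{u(\cdot,t)=x\})\sim T-\Theta(x,t)$ as $x\to\infty$.*

In the corollaries, $V_0=T-\tau_0$ and $\ell=\log\frac1{T-t}$.

**Corollary 2 (slowest rate).** *Every admissible flow is Type II, and*
$$\liminf_{t\to T}\ (T-t)\sqrt\ell\ \sup_{M_t}H\ \ge\ \sqrt T.$$

**Corollary 3 (characterization of the rate in [IWZ]).** *Let $a>0$. An admissible flow satisfies $\sup_{M_t}H\sim a/(T-t)$ if and only if*
$$\lim_{x\to\infty}V_0(x+s)/V_0(x)=e^{-s/a}\quad\text{for all }s\in\mathbb R.$$
*If $V_0(x)\sim ce^{-x/a}$, then $X(t)=a\log\frac c{T-t}+\frac Ta+o(1)$.*

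**Corollary 4 (new rates).** *Over every $\Omega$ as above, the following rates occur.*

*(a) $\sup_{M_t}H\sim\Lambda(t)$, for any positive $\Lambda\in C^1([0,T))$ with $\Lambda\to\infty$ and $\Lambda'/\Lambda^2\to0$. In particular, the blow-up can be arbitrarily fast.*

*(b) If $V_0(x)=Te^{-cx^\beta}$ for large $x$, where $c>0$, then*
$$(T-t)\sup_{M_t}H\sim\begin{cases}\beta^{-1}c^{-1/\beta}\,\ell^{-1+1/\beta},&1<\beta<2,\\ \sqrt{T+1/(4c)}\ \ell^{-1/2},&\beta=2,\\ \sqrt T\ \ell^{-1/2},&\beta>2.\end{cases}$$

*So Corollary 2 is sharp, including the constant. If $\Omega$ is a ball, the examples in (b), and those in (a) with $\Lambda$ nondecreasing, can be taken convex and rotationally symmetric.*

**Corollary 5 (stability).** *Replace an admissible $u_0$ by $u_0+\varphi$, for any $\varphi\in C_c^\infty(\Omega)$. The new flow has the same bowl limit, and its tip satisfies $\tilde K/K\to1$ and $\tilde X-X\to0$.*

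The initial data of [IWZ] are admissible with $V_0=ce^{-x/a}$ for large $x$, so the main theorem of that paper is a special case. The data of [IW] have power-law tails. Corollary 5 answers the stability question of [GIKW2] for compactly supported perturbations that keep the hypersurface a smooth graph.

The proof studies $\tau(x,t)=t+\mathsf T(\{u(\cdot,t)=x\})$. We show that this function of one space variable solves the heat equation up to an error that is superlinear in the slope (Section 4). Two maximum principle arguments then compare $\tau$ with $\Theta$, using boundary conditions supplied by the bowl (Section 5).

## 2. The extinction time

For $\Sigma\in\mathscr R$ and a small function $w$ on $\Sigma$, let $\Sigma_w$ be the outward normal graph of $w$. Stability of round points is well known; see for example [KS]. We need the following differentiable version.

**Lemma 6.** *Let $\Sigma\in\mathscr R$ and $r\ge1$. There are an integer $q$, a ball $\mathcal U$ about $0$ in $C^q(\Sigma)$, and $c>0$ with the following properties. For $w\in\mathcal U$, $\Sigma_w$ shrinks to a round point. The map $w\mapsto\mathsf T(\Sigma_w)$ is $C^r$ on $\mathcal U$, with bounded derivatives. Finally,*
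$$d\mathsf T_w[v]\ge c\int_\Sigma v\qquad\text{for }v\ge0.\tag{2.1}$$

*Proof.* First consider hypersurfaces near a sphere. The support function evolves by $h_t=-\operatorname{tr}(\nabla^2h+hI)^{-1}$ on $S^m$. Substitute
$$h(\omega,t)=\sqrt{2m(\theta-t)}\,(1+\psi(\omega,s))+y\cdot\omega,\qquad s=-\log(1-t/\theta).$$
This gives
$$\psi_s=\mathcal F(\psi):=\tfrac12(1+\psi)-\tfrac1{2m}\operatorname{tr}\big(\nabla^2\psi+(1+\psi)I\big)^{-1}.$$
We have $\mathcal F(0)=0$ and $d\mathcal F_0=1+\frac1{2m}\Delta$. The eigenvalues are $1$ and $\frac12$ on spherical harmonics of degrees $0$ and $1$, and at most $-1/m$ on the others. Let $\Pi$ be the projection onto degrees $\ge2$.

Consider the map $\psi\mapsto(\psi_s-\mathcal F(\psi),\Pi\psi(\cdot,0))$ in parabolic Hölder spaces on $S^m\times[0,\infty)$ with weight $e^{s/2m}$. It is smooth near $0$. Its derivative at $0$ is an isomorphism: solve forward in time on the range of $\Pi$, and integrate the remaining modes from $s=\infty$.

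The inverse function theorem gives decaying solutions $\psi_\phi$ that depend smoothly on small $\phi\in\Pi C^{2,\alpha}$, with $\psi_\phi(\cdot,0)=\phi+O(\|\phi\|^2)$. Therefore
$$(\theta,y,\phi)\mapsto\sqrt{2m\theta}\,(1+\psi_\phi(\cdot,0))+y\cdot\omega$$
is a local diffeomorphism into $C^{2,\alpha}(S^m)$ near $\phi=0$. The first component of its inverse is $\mathsf T$. So $\mathsf T$ is a smooth function of $h$ near spheres.

For general $\Sigma$, choose a time $t_1>0$ at which its flow lies in this neighbourhood, up to scaling and translation. By the implicit function theorem, the flow of $\Sigma_w$ exists up to time $t_1$ as a normal graph over the flow of $\Sigma$, and depends smoothly on $w$ in Hölder spaces. Passing from a normal graph to its support function is a $C^r$ operation, at the cost of finitely many derivatives. This proves the regularity claim for large $q$.

A variation $v\ge0$ evolves by a linear parabolic equation on a closed connected manifold, with coefficients controlled uniformly for $w\in\mathcal U$. The fundamental solution has a positive lower bound at time $t_1$. Hence the variation of the support function at that time satisfies $\dot h\ge c'(\int v)\,h$, where we take the origin inside the convex hypersurface. The functional $\mathsf T$ is monotone by the comparison principle, and $d\mathsf T_h[h]=2\mathsf T(h)$ by scaling. This gives (2.1). ∎

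## 3. Geometry of the flow

Let $\partial\Omega_t$ be the flow of $\partial\Omega$. Let $\nu$ be the vertical component of the inward unit normal of $M_t$. Both $\nu$ and $H$ solve the Jacobi equation
$$(\partial_t-\Delta)\varphi=|A|^2\varphi.\tag{3.1}$$
The next lemma is essentially contained in [SS, Ma].

**Lemma 7.** *There is a unique complete flow $M_t$, $0\le t<T$, starting at $M_0$ and with bounded curvature on compact time intervals. Each $M_t$ is the graph of a smooth function on $\Omega_t$ that tends to $+\infty$ at $\partial\Omega_t$. As $x\to\infty$, $M_t-x\mathbf e\to\partial\Omega_t\times\mathbb R$ locally smoothly, uniformly on compact subintervals of $[0,T)$.*

*Proof.* By [EH, CY] there is a unique maximal such flow on some interval $[0,T^*)$. All derivatives of its curvature are bounded on compact time intervals. Compactness and uniqueness, applied to its vertical translates, give the convergence to the cylinder. In particular $T^*\le T$.

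The end remains embedded, so the maximum principle keeps $M_t$ embedded. By (3.1), $\nu>0$. Thus $M_t$ bounds an epigraph whose horizontal sections increase to $\Omega_t$.

Suppose $T^*<T$. Pseudolocality [CY], applied shortly before $T^*$, bounds the curvature up to time $T^*$ on some region $\{x\ge a\}$. By the strong maximum principle, $\nu\ge c>0$ on $\{x=a+1\}$ up to time $T^*$. The maximum principle for $|A|^2/\nu^2$ then bounds $|A|$ on the compact part $\{x\le a+1\}$. This contradicts maximality. ∎

### The bowl

The unit-speed bowl is the graph $x=U(|y|)$, where
$$U''=(1+U'^2)(1-mU'/r),\qquad U(0)=U'(0)=0.$$
It is strictly convex, and $U'=r/m-1/r+O(r^{-2})$ as $r\to\infty$ [CSS]. Hence
$$U'(r)/r\to1/m,\qquad U''(r)\to1/m.\tag{3.2}$$
Its mean curvature $H=(1+U'^2)^{-1/2}$ decreases from $1$. Its rotational principal curvature $\kappa$ satisfies $(r^n\kappa)'=r^mH$, so $H/n\le\kappa\le1/n$. The remaining curvature $H-m\kappa$ thus lies in $(0,\kappa]$. Therefore
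$$H\le1,\qquad|A|^2\le1/n,\qquad\text{with equality at the tip.}\tag{3.3}$$

### Blow-up limits

A mean convex hypersurface is *$\alpha$-noncollapsed* if each point admits interior and exterior tangent balls of radius $\alpha/H$. It is *uniformly two-convex* if its two smallest principal curvatures satisfy $\lambda_1+\lambda_2\ge\beta H$ for some $\beta>0$. We use three known results.

* **(A)** [ALM, Theorem 2]. The interior and exterior sphere curvatures $\overline Z$ and $\underline Z$ of an embedded flow are a viscosity subsolution and a viscosity supersolution of (3.1), respectively. The proof is a local computation where the extremum defining them is attained. So it applies to properly embedded flows wherever $\overline Z>0$, respectively $\underline Z<0$.
* **(B)** [HK, Theorem 1.12]. Take $\alpha$-noncollapsed flows on backward parabolic balls about $(0,0)$ of radii tending to infinity, passing through $(0,0)$ with $H(0,0)\le1$. A subsequence converges locally smoothly on $\mathbb R^{n+1}\times(-\infty,0]$ to a convex ancient $\alpha$-noncollapsed flow.
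* **(C)** A noncompact, convex, noncollapsed, uniformly two-convex ancient flow is a bowl if it is strictly convex [BC1, BC2]. Otherwise it splits off a line and is a round shrinking $S^m\times\mathbb R$ [HK, Lemma 3.14].

**Lemma 8.** *As $t\to T$, $\inf_{M_t}H\to\infty$. If $t_i\to T$ and $z_i\in M_{t_i}$, the flows rescaled by $H(z_i,t_i)$ about $(z_i,t_i)$ subconverge to a vertical round cylinder or to a bowl moving in the direction $\mathbf e$.*

*Proof.* As in [Sm] and the last remark of [ALM], we replace $H$ by another positive solution of (3.1).

Choose $t_0$ so that $\partial\Omega_t$ is uniformly convex for $t\ge t_0$. Since it becomes round, there are $C_1,\beta>0$ such that
$$\overline Z,\,-\underline Z\le C_1H,\qquad\lambda_1+\lambda_2\ge2\beta H\qquad\text{on }\partial\Omega_t\times\mathbb R,\quad t_0\le t<T.$$
By Lemma 7 and $\nu>0$, we can choose $C_2$ and then $C_3>C_1$ so that on $M_{t_0}$
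$$F:=H+C_2\nu>0,\qquad\lambda_1+\lambda_2+C_2\nu\ge\beta H,\qquad\overline Z,\,-\underline Z\le C_3F.\tag{3.4}$$

On each compact subinterval of $[t_0,T)$, these inequalities hold strictly outside a compact set, again by Lemma 7. So they are preserved by the maximum principle. For the first use (3.1), and for the third use (A). The second says that the tensor $A+\frac12(C_2\nu-\beta H)I$ is two-nonnegative. This tensor solves the tensor version of (3.1), so Hamilton's tensor maximum principle applies.

The interior tangent balls of radius $1/(C_3F)$ lie in $\Omega_t\times\mathbb R$, and $\operatorname{diam}\Omega_t\to0$. Hence $\inf F\to\infty$. Since $0<\nu\le1$, we get $H/F\to1$ uniformly. So for $t$ near $T$ the flow is mean convex, noncollapsed and uniformly two-convex.

Now apply (B). The limiting region is mapped into itself by upward translations, so it is noncompact and (C) applies. The same property forces the axis to be vertical and the bowl to open upwards. ∎

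A vertical cylinder has no horizontal tangent plane, and the bowl has one only at its tip. So for $t$ near $T$, every critical point of $u(\cdot,t)$ is a nondegenerate local minimum. Their basins under the gradient flow are disjoint open sets covering the connected set $\Omega_t$. Hence there is exactly one critical point. By Morse theory, every slice
$$\Gamma(x,t)=\{u(\cdot,t)=x\},\qquad x>X(t),$$
is a sphere, and in particular is connected.

The functions $X$ and $K$ are smooth, $X'=K$, and $K\to\infty$. Every blow-up limit at the tip is the unit-speed bowl with its tip at the origin. **This proves part 1 of Theorem 1.**

### Slices

Wherever $\Gamma(x,t)$ is a regular level set belonging to $\mathscr R$, define
$$\rho=\mathsf T(\Gamma(x,t)),\qquad\tau=t+\rho,\qquad f=\tau_x,\qquad p=f/\sqrt\rho.$$
By Lemma 6 these functions are smooth and $f>0$. The quantity $p$ is a scale-invariant slope. By comparison, $\rho\le T-t$. Lemmas 6 and 7 give, for each $t_2<T$,
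$$\tau\to T\quad\text{and}\quad p\to0\qquad\text{as }x\to\infty,\text{ uniformly for }t\in[0,t_2].\tag{3.5}$$

**Lemma 9.** *Let $t_i\to T$ and $K(t_i)(x_i-X(t_i))\to h\in(0,\infty]$. Then $\Gamma(x_i,t_i)\in\mathscr R$ for large $i$, and the following limits hold at $(x_i,t_i)$.*

*(a) If $h=U(R)<\infty$, then*
$$K^2\rho\to\frac{R^2}{2m},\quad Kf\to\frac R{mU'(R)},\quad p\to\varepsilon_R:=\frac{\sqrt{2/m}}{U'(R)},\quad\frac{\rho f_x}{f^2}\to\frac12\Big(1-\frac{RU''(R)}{U'(R)}\Big).$$

*(b) If $h=\infty$ and $z_i\in M_{t_i}$ has height $x_i$, then every blow-up limit at $z_i$ is a cylinder, $H(z_i,t_i)^2\rho\to m/2$, and $p\to0$.*

*Proof.* (a) Rescale about the tip. The slices are connected, so those at rescaled heights near $h$ converge in their entirety to the round slices of the bowl. By Lemma 6,
$$K^2\rho(X+s/K,t_i)\to U^{-1}(s)^2/2m$$
in $C^2$ near $s=h$. Differentiating gives the formulas.

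(b) If a limit were a bowl, its tip would be a limit of critical points, hence of the tips of $M_{t_i}$. That would force $h<\infty$. So the limit is a vertical cylinder of radius $m$, and we conclude as in (a). ∎

Put
$$\gamma_R(t)=X(t)+U(R)/K(t).$$
By Lemmas 6, 7 and 9, we can fix $t_*\in(T/2,T)$ and $a_0$ so that $\tau$ is defined near every point of
$$\mathcal D=\{0\le t\le t_*,\ x\ge a_0\}\cup\{t_*\le t<T,\ x\ge\gamma_1(t)\}.$$

## 4. Reduction to one dimension

Write $\Box=\partial_t-\partial_x^2$ and $S=\Box\tau$. Then $\Box f=S_x$ and $\Box\rho=S-1$.

**Proposition 10.** *There is a constant $C_0$ such that on $\mathcal D$*
$$|S|\le C_0\,p^{3/2},\qquad|S_x|\le C_0\,p^{1/3}f/\rho.\tag{4.1}$$

*Proof.* Both inequalities are scale invariant. It suffices to show that every sequence $(x_i,t_i)\in\mathcal D$ has a subsequence along which they hold with some constant.

Translate and rescale so that $x_i=0$ and $\rho(x_i,t_i)=1$. Along a subsequence, the hypersurfaces converge smoothly in a slab about $\{x=0\}$. The limit is transverse to $\{x=0\}$, and its slice $\Sigma$ there belongs to $\mathscr R$. If $t_i\to T$, this follows from Lemma 9 and its proof. Otherwise it follows from Lemma 7 when the original heights tend to infinity, and from compactness when they are bounded.

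Apply Lemma 6 to $\Sigma$ with $r=3$. For some $\delta>0$ and all large $i$, the slices with $|x|\le\delta$ are normal graphs $\Sigma_{w(\cdot,x,t_i)}$ with $w(\cdot,x,t_i)\in\mathcal U$. All spatial derivatives of $w$ are bounded independently of $i$. The sublevel sets of $u$ are nested, so $v:=w_x\ge0$.

Let $s(y)$ be the signed distance to $\Sigma$ and $\pi(y)$ the nearest point of $\Sigma$. On its zero set, $\phi=s(y)-w(\pi(y),x,t)$ satisfies
$$\phi_t=\Delta_y\phi+\phi_{xx}-\frac{D_y^2\phi(D_y\phi,D_y\phi)+2\phi_x\,D_y\phi_x\cdot D_y\phi+\phi_x^2\phi_{xx}}{|D_y\phi|^2+\phi_x^2}.$$
Here $|D_y\phi|\ge1$ and $\phi_x=-v$. It follows that
$$w_t=Q(w)+w_{xx}+\mathcal E,\qquad\mathcal E=v\,(c_1v+\langle c_2,\nabla v\rangle).$$
In this formula, $w_t=Q(w)$ is mean curvature flow in $\mathbb R^n$, and the coefficients $c_1,c_2$ have uniformly bounded spatial derivatives of all orders.

By the definition of extinction time, $d\mathsf T_w[Q(w)]=-1$. Hence
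$$\tau_t=d\mathsf T_w[w_{xx}+\mathcal E],\qquad\tau_{xx}=d\mathsf T_w[w_{xx}]+d^2\mathsf T_w[v,v].$$
The linear terms cancel, leaving
$$S=d\mathsf T_w[\mathcal E]-d^2\mathsf T_w[v,v].$$
Let $\|\cdot\|$ denote the $C^{q+1}(\Sigma)$ norm at $x=0$. Then
$$|S|\le C\|v\|^2,\qquad|S_x|\le C\|v\|\,(\|v\|+\|v_x\|).$$

By (2.1), $\|v\|_{L^1(\Sigma)}\le Cf$. Since $v\ge0$ on $[-\delta,\delta]$ and $v,v_{xx}$ are bounded, Taylor's formula gives $|v_x|\le C\sqrt v$ at $x=0$. So $\|v_x\|_{L^1(\Sigma)}\le C\sqrt f$. Interpolating on $\Sigma$ between $L^1$ and a sufficiently high bounded norm gives
$$\|v\|\le Cf^{8/9},\qquad\|v_x\|\le Cf^{4/9}.$$
As $f$ is bounded, we get $|S|\le Cf^{3/2}$ and $|S_x|\le Cf^{4/3}$. This is (4.1) when $\rho=1$. ∎

## 5. Comparison with the heat equation

Put
$$g=\tau_0',\qquad E=\Theta_x=G_t*g,\qquad N=\|g\|_\infty+2,\qquad L=\log(N/E),\qquad\chi_a=G_t*\mathbf 1_{(-\infty,a)}.$$
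As $x\to\infty$, $E\to0$ and $\Theta\to T$, uniformly for $t\le T$.

### 5.1 Facts about the heat equation

If $\Phi=G_t*\phi$ with $0\le\phi\le B$ and $\Phi>0$, then Hamilton's estimate [Ha] states that
$$t\,(\Phi_x/\Phi)^2\le\log(B/\Phi).\tag{5.1}$$
For a direct proof, let $l=\Phi_x/\Phi$. The probability measure $\phi(x+z)G_t(z)\,dz/\Phi$ has mean $2tl$. Jensen's inequality for $e^{lz}$ gives $e^{2tl^2}\le(B/\Phi)e^{tl^2}$, which is (5.1).

In particular, $\sqrt L$ is uniformly Lipschitz in $x$ for $t\ge T/2$. So for such $t$, and where $L(x,t)\ge1$,
$$|x'-x|\sqrt{L(x,t)}\to0\quad\Longrightarrow\quad E(x',t)/E(x,t)\to1.\tag{5.2}$$

For each $a$ and all sufficiently large $x$, we also have
$$\chi_a\le C_ae^{-x/2T}E\quad(0<t\le T),\qquad L\le Cx^2\quad(T/2\le t\le T).\tag{5.3}$$
To see this, increase $a$ so that $g\ge c>0$ on $[a+1,a+2]$. For $x\ge a+2$ we then have $E\ge c\,G_t(x-a-1)$ and $\chi_a\le T\,G_t(x-a)$, and (5.3) follows.

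### 5.2 The derivative

**Lemma 11.** *For each $t_2<T$, $f/E\to1$ as $x\to\infty$, uniformly for $t\in[0,t_2]$.*

*Proof.* Let $\eta>0$. By (3.5) and (4.1), for large $a$ we have $|\Box f|\le\eta f$ and $f\le N$ on $[a,\infty)\times[0,t_2]$. Also $f(\cdot,0)=g$ there. Since $\chi_a=\frac12$ on $x=a$, the maximum principle for bounded functions gives
$$e^{-\eta t}f\le E+2N\chi_a,\qquad e^{\eta t}f\ge E-2N\chi_a.$$
Use (5.3), then let $\eta\to0$. ∎

The next proposition extends this comparison up to the singular time.

**Proposition 12.** *Let $0<\eta\le\frac12$. For all sufficiently large $R$, $\gamma_R(t)\to\infty$ and*
$$\limsup_{t\to T}\ \sup_{x\ge\gamma_R(t)}|\log(f/E)|\le6\eta.$$

*Proof.* We choose first $R$ large, then $t_1\ge\max(t_*,T-\eta)$ close to $T$. Constants $C$ are independent of $\eta$, $R$ and $t_1$. Write $\varepsilon=\varepsilon_R$, $\gamma=\gamma_R$, and
$$\mathcal N=\{t_1\le t<T,\ x\ge\gamma(t)\}.$$
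Note that $\varepsilon_R$ decreases to $0$ as $R\to\infty$. By Lemma 9 and (3.2), we may assume
$$p\le2\varepsilon\ \text{ on }\mathcal N,\qquad p\ge\frac\varepsilon2\ \text{ and }\ \frac{\rho|f_x|}{f^2}\le\frac\eta{100}\ \text{ on }x=\gamma(t).\tag{5.4}$$
In particular $f\le2\varepsilon\sqrt{T-t}$ on $\mathcal N$. So once $R$ is fixed, the choice of $t_1$ makes $f$ as small as we wish.

*Comparison functions.* By Lemma 11 there is $a>\gamma(t_1)$ with $|\log(f/E)|\le\eta$ for $t=t_1$ and $x\ge a$. Set
$$\Phi_+=E+2\chi_a,\qquad\Phi_-=G_t*(g\mathbf 1_{(a',\infty)}).$$
Choose $a'$ so large that $\Phi_-\le f$ on $[\gamma(t_1),a]$ at time $t_1$. On that interval we also have $f\le1\le\Phi_+$. The initial data of both functions lie between $0$ and $N$. Moreover $\Phi_-\le E\le\Phi_+$, and by (5.3), $\Phi_\pm/E\to1$ as $x\to\infty$, uniformly in $t$.

Fix a sign $\sigma=\pm1$ and write $\Phi=\Phi_\sigma$. Define
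$$b=\eta\Big(\frac p{2\varepsilon}\Big)^{1/3}\in(0,\eta],\qquad J=\sigma\log\frac f\Phi-3b-(t-t_1).$$
We claim that $J<2\eta$ on $\mathcal N$.

At $t=t_1$ we have $J\le\eta$. By Lemma 11, $\limsup_{x\to\infty}J\le0$ uniformly on compact time intervals. So if the claim fails, there is a first time at which $J$ has a spatial maximum equal to $2\eta$. We work at that maximum point, where $|\log(f/\Phi)|\le6\eta\le3$. Put
$$k=f_x/f,\qquad l=\Phi_x/\Phi,\qquad j=f/(2\rho).$$
Then $(\log p)_x=k-j$. Using also (5.1),
$$J_x=\sigma(k-l)-b(k-j),\qquad l^2\le\frac2T\log\frac{e^3N}f.\tag{5.5}$$

*Case 1: the point lies on $x=\gamma(t)$.* By (5.4), $b\ge\eta/2$, $|k|\le\eta j/50$, and $j=p^2/(2f)\ge\varepsilon^2/(8f)$. Hence
$$J_x\ge bj-2|k|-|l|\ge\frac{\eta\varepsilon^2}{32f}-\Big(\frac2T\log\frac{e^3N}f\Big)^{1/2}>0,$$
since $f$ is small. This is impossible at a maximum on the left boundary.

*Case 2: the point has $x>\gamma(t)$.* Then $J_x=0$ and $\Box J\ge0$. Direct computation gives
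$$\Box\log f=\frac{S_x}f+k^2,\qquad\Box\log\Phi=l^2,\qquad\Box\log\rho=\frac{S-1}\rho+4j^2,$$
$$\Box(3b)=b\Big(\Box\log p-\tfrac13(k-j)^2\Big).$$
From $J_x=0$ we get $\sigma(k^2-l^2)=b(k-j)(k+l)$. Since $b\le\frac12$, we also get $|k|\le2|l|+j$. Therefore
$$\Box J=(\sigma-b)\frac{S_x}f+b\Big[(k-j)(k+l)-k^2+2j^2+\tfrac13(k-j)^2-\frac{1-S}{2\rho}\Big]-1.$$
By (4.1) and (5.4),
$$\frac{|S_x|}f\le\frac{C\varepsilon^{1/3}}\eta\,\frac b\rho,\qquad|S|\le C\varepsilon^{3/2},\qquad j^2\le\frac{\varepsilon^2}\rho.$$
So if $R$ is large in terms of $\eta$,
$$0\le\Box J\le b\Big(Cl^2-\frac1{4\rho}\Big)-1.$$
This forces both $\rho^{-1}\le Cl^2$ and $1\le Cbl^2$. Since $b\le(f/\varepsilon)^{1/3}\rho^{-1/6}$, (5.5) gives
$$1\le C(f/\varepsilon)^{1/3}|l|^{7/3}\le C(f/\varepsilon)^{1/3}\big(\log(e^3N/f)\big)^{7/6}.$$
This is false when $f$ is small, and the claim follows.

We have shown that $e^{-6\eta}\Phi_-\le f\le e^{6\eta}\Phi_+$ on $\mathcal N$. In particular $\Phi_-(\gamma(t),t)\to0$ as $t\to T$. The function $\Phi_-$ is positive and continuous on $\mathbb R\times[T/2,T]$, and $\gamma$ is bounded below. Hence $\gamma(t)\to\infty$. Since $\Phi_\pm/E\to1$ at infinity, the proposition follows. ∎

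### 5.3 The function itself

**Proposition 13.** *For $R$ large and $t$ near $T$, we have $|\tau-\Theta|\le CEL^{-3/4}$ at $(\gamma_R(t),t)$.*

*Proof.* Apply Proposition 12 with $\eta=1/20$. Take $R$ large, and write $\gamma=\gamma_R$ and $\varepsilon=\varepsilon_R$. Fix $t_1$ so that (5.4) holds and $\frac12\le f/E\le2$ on $\mathcal N$. For large $a>\gamma(t_1)$, let
$$\mathcal N_a=\{x\ge a,\ 0\le t\le t_1\}\cup(\mathcal N\cap\{x\ge a\})\subset\mathcal D.$$
By Lemma 11 and (3.5), we may assume that on $\mathcal N_a$:

* $\frac12\le f/E\le2$ and $p\le2\varepsilon$;
* $\rho\ge T/4$ when $t\le T/2$;
* $E$ is as small as we wish.

By (4.1), $|S|\le CE^{3/2}\rho^{-3/4}$ there.

Let $\psi(E)=EL^{-3/4}$. Then $\psi''=E^{-1}\big(\frac34L^{-7/4}+\frac{21}{16}L^{-11/4}\big)$. By (5.1), $tE_x^2\le E^2L$. Hence, for $L$ large,
$$\Box(t\psi(E))=\psi-t\psi''E_x^2\ge EL^{-3/4}\Big(\frac14-\frac{21}{16L}\Big)\ge\frac15EL^{-3/4}.$$
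Next let $P=E^{5/4}\rho^{1/4}$ and $l=E_x/E$. For $R$ large,
$$\frac{\Box P}P=\frac{S-1}{4\rho}-\frac5{16}\Big(l+\frac f\rho\Big)^2+\frac{p^2}{2\rho}\le-\frac1{8\rho}.$$

Define the barrier
$$B=t\,(\psi(E)-P)+2T\chi_a.$$
Since $E$ is small, $P\le\psi(E)/30$. So $B\ge0$ and
$$\Box B\ge\frac16EL^{-3/4}+\frac t8E^{5/4}\rho^{-3/4}>|S|.$$
For the last inequality, use the first term when $t\le T/2$ and the second when $t\ge T/2$.

Thus $W=\pm(\tau-\Theta)-B$ satisfies $\Box W<0$. We have $W\le0$ on $x=a$. Also $\limsup W\le0$ as $t\to0$, and as $x\to\infty$ on compact time intervals.

On the remaining boundary $x=\gamma(t)$, (5.4) gives $\rho\le16E^2/\varepsilon^2$. So there
$$P_x=\tfrac14E^{5/4}\rho^{-3/4}f+\tfrac54Pl\ge c\,\varepsilon^{3/2}E^{3/4}-CE.$$
Moreover $|f-E|+|\psi(E)_x|\le CE$, $(\chi_a)_x\le0$, and $t\ge T/2$. Since $E$ is small, $W_x>0$ on this boundary.

Hence $W$ has no positive maximum on $\mathcal N_a\cap\{t\le t_2\}$ for any $t_2<T$. So $|\tau-\Theta|\le B$. Finally, $\gamma(t)\to\infty$, and (5.3) gives $\chi_a\le CEL^{-3/4}$ for large $x$ and $t\ge T/2$. ∎

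## 6. Proof of Theorem 1

Part 1 was proved in Section 3. The final assertion follows by integrating Lemma 11 from $x$ to $\infty$ and using (3.5).

*Speed of the tip.* Take $\eta$ and $R$ as in Proposition 12. By Lemma 9(a),
$$\limsup_{t\to T}\Big|\log\big(K\,E(\gamma_R,t)\big)-\log\frac R{mU'(R)}\Big|\le6\eta.$$
Thus $\gamma_R-X=U(R)/K=O(E(\gamma_R,t))$, and (5.2) gives $E(X,t)\sim E(\gamma_R,t)$. Let $R\to\infty$ using (3.2), and then let $\eta\to0$. We obtain
$$K(t)\,E(X(t),t)\to1.\tag{6.1}$$

*Position of the tip.* Fix a large $R$, and let $E_0,L_0$ be the values of $E,L$ at $(\gamma_R(t),t)$. At this point $\tau-t=\rho=O(K^{-2})=O(E_0^2)$. Proposition 13 therefore gives
$$|\Theta(\gamma_R,t)-t|\le C'E_0L_0^{-3/4}.$$
By (5.2), $\Theta_x=(1+o(1))E_0$ on the interval $|x-\gamma_R|\le2C'L_0^{-3/4}$. So this interval contains $Y(t)$. Since $L_0\sim\log K$ and $\gamma_R-X=O(1/K)$, part 3 follows.

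It also follows that $Y\to\infty$ and $E(Y,t)\sim E(X,t)$. So $K\sim1/E(Y,t)$ by (6.1). Differentiating $\Theta(Y,t)=t$ gives $Y'=(1-E_x)/E$, and $E_x\to0$ by (5.1). Hence $K\sim Y'$.

*Maximal curvature.* Let $t_i\to T$ and let $z_i\in M_{t_i}$ have height $x_i$. After passing to a subsequence, there are two cases.

If $K(x_i-X)$ is bounded, then $z_i$ stays at bounded rescaled distance from the tip, because the slices are connected. By (3.3), $\limsup H/K\le1$ and $\limsup\sqrt n|A|/K\le1$ at $z_i$.

If $K(x_i-X)\to\infty$, then $f>0$ and Lemma 9(a) give $\liminf K^2\rho(x_i,t_i)\ge R^2/2m$ for every $R\ge1$. By Lemma 9(b), $H/K\to0$ and $|A|/K\to0$ at $z_i$.

At the tip itself, $H=K$ and $\sqrt n|A|\sim K$. This completes part 2. ∎

## 7. Proofs of the corollaries

Let $V=T-\Theta=G_t*V_0$. Then $V(Y(t),t)=T-t$, and Theorem 1 says that
$$(T-t)\sup_{M_t}H\ \sim\ \frac V{|V_x|}(Y(t),t).\tag{7.1}$$

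**Corollary 2.** By (5.1), $t(V_x/V)^2\le\log\frac T{T-t}$ at $(Y(t),t)$. Insert this in (7.1). ∎

**Corollary 5.** The two initial hypersurfaces share a profile, and hence the function $Y$. ∎

**Corollary 3.** Suppose the ratio condition holds. Since $V_0$ is positive, monotone and bounded, iteration gives $V_0(x+s)/V_0(x)\le Ce^{C|s|}$. By dominated convergence, as $x\to\infty$ and $t\to T$,
$$V/V_0\to e^{T/a^2},\qquad V_x/V_0\to-a^{-1}e^{T/a^2}.$$
The rate follows from (7.1). If $V_0\sim ce^{-x/a}$, then $T-t\sim ce^{T/a^2}e^{-Y/a}$. Together with part 3 of Theorem 1, this gives the formula for $X$.

Conversely, suppose the rate holds, so that $(T-t)Y'\to a$. Let $t(x)$ be the inverse of $Y$ for large $x$. Then $\frac d{dx}\log(T-t(x))\to-1/a$. By (5.1), $V_t=-E_x\to0$ as $x\to\infty$, uniformly on $[T/2,T]$. So $V(x,T)\sim T-t(x)$, and
$$V(x+s,T)/V(x,T)\to e^{-s/a}.$$

The probability measures $\mu_x=V_0(x+z)G_T(z)\,dz/V(x,T)$ therefore satisfy
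$$\int e^{sz/2T}d\mu_x=e^{s^2/4T}\,\frac{V(x+s,T)}{V(x,T)}\to e^{s^2/4T-s/a}\qquad\text{for all }s.$$
By the continuity theorem for moment generating functions, $\mu_x$ converges weakly to $e^{-T/a^2-z/a}G_T(z)\,dz$. So the monotone functions $z\mapsto V_0(x+z)/V(x,T)$ converge as distributions to the continuous function $e^{-T/a^2-z/a}$. Hence they converge pointwise, which gives the ratio condition. ∎

**Corollary 4.** *Realizing a profile.* Let $\tau_0$ be smooth for large $x$, with $\tau_0'>0$, $\tau_0\to T$, and all derivatives tending to $0$. Let $\Sigma^\delta$ be the inner parallel hypersurface of $\partial\Omega$ at distance $\delta$. By Lemma 6, $\delta\mapsto\mathsf T(\Sigma^\delta)$ is smooth near $0$ with negative derivative.

For large $x$, define $\delta(x)$ by $\mathsf T(\Sigma^{\delta(x)})=\tau_0(x)$. Set $u_0=x$ on $\Sigma^{\delta(x)}$ and extend $u_0$ smoothly to $\Omega$. The graph is admissible and has the given profile.

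Over a ball, the slice at height $x$ has radius $\sqrt{2m\tau_0(x)}$. If $\tau_0$ is eventually concave, so is this radius, and the extension can be chosen convex and rotationally symmetric.

(a) The hypotheses give $1/\Lambda=o(T-t)$, so $\xi(t)=\int_0^t\Lambda\to\infty$. Let $\theta=\xi^{-1}$, extended by $0$ to $x<0$. Then
$$\theta'=1/\Lambda(\theta)\to0,\qquad(\log\theta')'=(1/\Lambda)'(\theta)\to0.$$
Let $\tau_0$ be the convolution of $\theta$ with a nonnegative mollifier supported in $[-1,1]$. It is realizable as above, and it is eventually concave if $\Lambda$ is nondecreasing.

As $x\to\infty$, $g(x+s)/\theta'(x)\to1$ locally uniformly in $s$, and this ratio is bounded by $Ce^{|s|}$. By dominated convergence, uniformly for $t\le T$ and locally uniformly in $s$,
$$E(x+s,t)\sim\theta'(x),\qquad\Theta(x,t)-\theta(x)=O(\theta'(x)).$$
Taking $x=\xi(t)$ gives $Y(t)=\xi(t)+O(1)$. Hence $K\sim1/\theta'(\xi(t))=\Lambda(t)$.

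To exceed a given positive continuous function $\Lambda_0$ on $[0,T)$, take $1/\Lambda(t)=\int_t^T\omega$. Here $\omega$ is positive, continuous, decreasing to $0$, and at most $1/(T\Lambda_0)$.

(b) Take $V_0=Te^{-cx_+^\beta}$ on all of $\mathbb R$. Convolution preserves log-concavity, so $W=-\log V$ is convex in $x$. Put
$$I(x,t)=\min_{0\le z\le x}\Big(cz^\beta+\frac{(x-z)^2}{4t}\Big).$$
For large $x$ and $t\in[T/2,T]$, splitting the convolution integral at $0$ and $x$ gives $V\le Cxe^{-I}$. Integrating only over the unit interval to the left of a minimizer gives $V\ge e^{-I-Cx}$. So $W=I+O(x)$.

Therefore $W\sim\kappa x^\mu$ as $x\to\infty$ and $t\to T$, where
$$(\mu,\kappa)=\begin{cases}(\beta,\ c),&1<\beta<2,\\(2,\ (4T+1/c)^{-1}),&\beta=2,\\(2,\ (4T)^{-1}),&\beta>2.\end{cases}$$
The convex functions $s\mapsto W(sx,t)/x^\mu$ converge to $\kappa s^\mu$ for $s>0$, so their derivatives converge too. Hence $W_x\sim\mu\kappa^{1/\mu}W^{1-1/\mu}$. At $(Y(t),t)$ we have $W=\ell$, and (7.1) gives the stated rates. ∎
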